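\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{lem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\barH}{\overline{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Strict convexity of the effective Hamiltonian]{Strict convexity of the effective Hamiltonian for viscous Hamilton-Jacobi equations in random media}
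\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the effective Hamiltonian of a uniformly elliptic, locally uniformly convex viscous Hamilton-Jacobi equation is strictly convex outside its set of minimizers, in every dimension $d\geq2$. The coefficients are local functions of an i.i.d.\ field with an arbitrary law. As consequences, sublinear correctors exist for every slope outside this set, and the limit shapes of the metric problem are continuously differentiable at every level above the minimum.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal statement of results}
We study the equation
\begin{equation}\label{e.VHJ}
u^\ep_t-\ep\tr\left(A\left(\frac x\ep\right)D^2u^\ep\right)+H\left(Du^\ep,\frac x\ep\right)=0\quad\mbox{in }\Rd\times(0,\infty),
\end{equation}
in which $A$ and $H$ are stationary random fields and $H$ is convex in the gradient. Lions and Souganidis~\cite{LS2} and Kosygina, Rezakhanlou and Varadhan~\cite{KRV} showed that $u^\ep$ converges to the solution of a deterministic equation $u_t+\barH(Du)=0$; see also~\cite{AT2}. Armstrong and Cardaliaguet~\cite{AC} obtained an algebraic rate for a class of media with a finite range of dependence.

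These works produce $\barH$ from an abstract limit and tell us little about its shape beyond convexity. This is a real obstacle. The comparison in~\cite{AC} between the metric problem and the cell problem applies directly only at exposed points of the sublevel sets of $\barH$, and the other slopes are reached by approximation, with a loss in the rate. Cardaliaguet and Souganidis~\cite{CS} constructed correctors at the extreme points of these sets, but their theorem does not say whether a given slope is extreme. Both difficulties lead to the question of whether the graph of $\barH$ can contain a segment outside the \emph{flat spot} $\{\barH=\min\barH\}$.

The question is also familiar in probability. For
\begin{equation}\label{e.quad}
H(p,x)=p\cdot A(x)p+b(x)\cdot p-V(x)
\end{equation}
it concerns, by duality, the differentiability of the Lyapunov exponents and of the quenched large deviation rate function of a diffusion in a random environment~\cite{Sz,AT2}. Its counterpart in first-passage percolation is the differentiability of the limit shape, one of the oldest problems of that subject~\cite{ADH}.

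We show that there are no such segments. The result holds in every dimension $d\geq2$ and at any strength of the disorder. The Hamiltonian need not be quadratic, the diffusion matrix and the drift may be random, and no regularity or symmetry is required of the law.

\subsection{Hypotheses}
Fix $d\geq2$, $\gamma>1$ and $\Lambda\geq1$. Let $S$ be a standard Borel space, and let $\P$ be a product measure with identical marginals on $\Omega:=S^{\Z^d}$. Put $(\tau_z\omega)_y:=\omega_{y+z}$. We assume that
\begin{equation}\label{e.local}
A(x,\omega)\mbox{ and }H(p,x,\omega)\mbox{ are measurable functions of }\{\omega_y:|y-x|\leq\Lambda\}
\end{equation}
and that, for $z\in\Z^d$,
\begin{equation}\label{e.stat}
A(x+z,\omega)=A(x,\tau_z\omega),\qquad H(p,x+z,\omega)=H(p,x,\tau_z\omega).
\end{equation}
For every $\omega$, the matrix $A$ is symmetric with
\begin{equation}\label{e.A}
\Lambda^{-1}I\leq A(x)\leq\Lambda I,\qquad|A(x)-A(y)|\leq\Lambda|x-y|,
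\end{equation}
and $H$ is $C^2$ in $p$ with
\begin{equation}\label{e.H}
\begin{gathered}
\Lambda^{-1}|p|^\gamma-\Lambda\leq H(p,x)\leq\Lambda(|p|^\gamma+1),\qquad|D_pH(p,x)|\leq\Lambda(|p|+1)^{\gamma-1},\\
|H(p,x)-H(p,y)|\leq\Lambda(|p|^\gamma+1)|x-y|.
\end{gathered}
\end{equation}
Finally, for each $K$ there is a deterministic $\Lambda_K\geq1$ such that
\begin{equation}\label{e.convex}
\Lambda_K^{-1}I\leq D^2_pH(p,x)\leq\Lambda_KI\quad\mbox{for }|p|\leq K.
\end{equation}

These hypotheses are in force throughout. They allow~\eqref{e.quad} with coefficients built from a Poisson point process or a Bernoulli checkerboard. The law of $\omega_0$ may have atoms, and the coefficients need not be continuous in $\omega$. Uniform ellipticity, \eqref{e.local} and~\eqref{e.convex} are stronger than the corresponding assumptions of~\cite{AC}. On the other hand, we do not need the condition $H(p,x)\geq H(0,x)$ imposed there, which excludes a random drift.

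\subsection{Strict convexity of the effective Hamiltonian}

\begin{thm}\label{t.main}
If $\barH(p)>\min\barH$, then for every $q\in\Rd\setminus\{0\}$,
\[
\barH(p+q)+\barH(p-q)>2\barH(p).
\]
In particular, every segment on which $\barH$ is affine lies in the flat spot.
\end{thm}

One should not expect such a statement from ergodicity alone: in stationary first-passage percolation, every symmetric convex body is a limit shape~\cite{HM}. The closest earlier results are of two kinds. Bakhtin and Dow~\cite{BD1,BD2,BD3} proved differentiability of the shape function for continuous models of polymers, Hamilton-Jacobi equations in dynamic media and first-passage percolation. They shear the medium, and need the sheared medium to be a smooth perturbation of a copy of the original. More recently, a preprint of OpenAI~\cite{O} treated planar first-passage percolation with gamma weights, and Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{JRS} adapted its path-counting argument to the planar corner growth model with general weights.

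The idea of deforming the medium by a map that preserves its law is borrowed from Bakhtin and Dow. Our deformation is discontinuous: we slide a half-space by a lattice vector. Its effect is of order one, and the work lies in showing that the optimal path can follow it by a local adjustment with a small mean cost. For this we combine a logarithmic entropy bound with the discrete Hilbert transform. This step was suggested by Kolmogorov's interpolation criterion and the rigidity phenomenon of Ghosh and Peres~\cite{GP}.

We do not prove that $\barH$ is differentiable, and we make no claim about segments in the boundary of the flat spot. Finite-range media which are not of the form~\eqref{e.local} are also left open.

\subsection{Correctors and the limit shape}
For $\delta>0$, let $v^\delta(\cdot,p)$ be the bounded solution of the approximate cell problem
\[
\delta v^\delta-\tr(A(x)D^2v^\delta)+H(p+Dv^\delta,x)=0\quad\mbox{in }\Rd.
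\]
The existence of correctors, that is, of sublinear solutions of the limiting equation, was raised by Lions and Souganidis~\cite{LS1}, who showed that it can fail in random media. Theorem~\ref{t.main} and the argument of~\cite{CS} settle it off the flat spot.

\begin{thm}\label{t.corr}
If $\barH(p)>\min\barH$, then almost surely there is a Lipschitz solution of
\begin{equation}\label{e.cell}
-\tr(A(x)D^2v)+H(p+Dv,x)=\barH(p)\quad\mbox{in }\Rd,\qquad\lim_{|x|\to\infty}\frac{v(x)}{|x|}=0.
\end{equation}
Moreover, every subsequential limit in law $(A,H,v)$ of $(A,H,v^\delta-v^\delta(0))$ as $\delta\to0$ satisfies~\eqref{e.cell} almost surely.
\end{thm}

Let $\overline m_\mu(y):=\max\{p\cdot y:\barH(p)\leq\mu\}$ be the homogenized solution of the metric problem, and let $\overline L$ be the Legendre transform of $\barH$. For~\eqref{e.quad}, these are the Lyapunov exponent and, up to a reflection and an additive constant, the quenched rate function~\cite{AT2}.

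\begin{cor}\label{c.diff}
For every $\mu>\min\barH$, we have $\overline m_\mu\in C^1(\Rd\setminus\{0\})$. The function $\overline L$ is differentiable at every $y$ such that $\overline L$ is not affine on the segment $[0,y]$. If the flat spot is a single point, then $\barH$ is strictly convex on $\Rd$ and $\overline L\in C^1(\Rd)$.
\end{cor}

The last case occurs when $H(0,x)=0$ and $H(p,x)\geq\Lambda^{-1}|p|^\gamma$, which is the setting of the error estimates for $u^\ep$ in~\cite{AC}.

\subsection{Outline of the paper}
Section~\ref{s.basic} introduces the optimal diffusion, and Section~\ref{s.ball} shows that it is ballistic. Section~\ref{s.slide} explains the strategy and estimates the effect of one slide. The central step is in Section~\ref{s.inv}. Theorem~\ref{t.main} is proved in Section~\ref{s.main}, and its consequences in Section~\ref{s.cons}.

\section{Basic properties of the optimal diffusion}\label{s.basic}

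It is convenient to reverse time. We write
\[
F[v]:=-\partial_tv-\tr(A(x)D^2v)+H(Dv,x),
\]
and for $n\in\N$ we let $u_{p,n}(t,x,\omega)$ solve
\[
F[u]=0\quad\mbox{in }[0,n)\times\Rd,\qquad u(n,x)=p\cdot x.
\]
We use the following known facts.

\begin{prop}\label{p.known}
The following hold, with constants that are locally uniform in $p$ and independent of $n$, $\delta$ and $\omega$.
\begin{enumerate}
\item[(i)] There is a unique Lipschitz solution $u=u_{p,n}$. It is classical, and $|\partial_tu|+|Du|+|D^2u|\leq C$. Also $|Dv^\delta|\leq C$.
\item[(ii)] Almost surely and in $L^1$, $n^{-1}u_{p,n}(0,0)\to-\barH(p)$ and $\delta v^\delta(0,p)\to-\barH(p)$.
\item[(iii)] Almost surely there is a classical solution of $-\tr(AD^2\phi)+H(D\phi,x)=\barH(p)$ in $\Rd$ with $|D\phi|\leq C$.
\end{enumerate}
\end{prop}

For well-posedness and the Lipschitz bounds see~\cite{AT1,D}, applied to $H(p+\cdot,x)$. The bound on $D^2u$ follows from the local $L^r$ and Schauder estimates~\cite{LSU}. Statement (ii) is the homogenization theorem~\cite{LS2,AT2}; a uniform random shift in the unit cube makes our medium stationary and ergodic under $\Rd$. For (iii), take a locally uniform subsequential limit of $p\cdot x+v^\delta-v^\delta(0)$.

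Fix $p$ and $n$, and put $u=u_{p,n}$. For $z=(t,x)$, the \emph{optimal diffusion} $P^\omega_z$ is the law of the process $X$ on $[t,n]$ which starts at $x$ and has generator
\[
\tr(AD^2)+b\cdot D,\qquad b:=-D_pH(Du,x).
\]
We write $E^\omega_z$ for its expectation and $\|\cdot\|$ for the total variation distance.

Any diffusion with a uniformly elliptic Lipschitz matrix and a bounded drift satisfies
\begin{equation}\label{e.disp}
P\Big[\sup_{t\leq t'\leq t+s}|X_{t'}-X_t|>C_0s+r\Big]\leq C\exp(-cr^2/s).
\end{equation}
By Aronson's estimates and interior H\"older regularity~\cite{Ar}, its transition density over a unit time satisfies, for some $\alpha>0$,
\begin{equation}\label{e.heat}
\begin{gathered}
c\exp(-C|x-y|^2)\leq\mathsf p(x,y)\leq C\exp(-c|x-y|^2),\\
\int|\mathsf p(x,y)-\mathsf p(x',y)|\,dy\leq C|x-x'|^\alpha.
\end{gathered}
\end{equation}

The symbol $\Ex$ stands for a nonnegative random variable, which may change from line to line, with $P[\Ex>r]\leq C\exp(-cr)$. For example, a continuous martingale $\mathcal N$ starting at zero satisfies $\sup_t|\mathcal N_t|\leq\sup_t\langle\mathcal N\rangle_t+\Ex$. For stopping times $\mathsf t\leq\mathsf t'$ and a function $f$, we write
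\[
[f]_{\mathsf t}^{\mathsf t'}:=f(\mathsf t,X_{\mathsf t})-f(\mathsf t',X_{\mathsf t'}).
\]
The next lemma is our substitute for the Hopf-Cole transform.

\begin{lem}\label{l.super}
Let $v\in C^{1,2}$ with $|Dv|\leq K$, and set $w:=v-u$. Under $P^\omega_z$,
\begin{equation}\label{e.ito}
dw(t,X_t)=(B-F[v])\,dt+d\mathcal N_t,
\end{equation}
where $\mathcal N$ is a martingale, $c|Dw|^2\leq B\leq C|Dw|^2$ and $d\langle\mathcal N\rangle\leq CB\,dt$. For small $\theta>0$, the process
\[
\exp\Big(-\theta w(t,X_t)+\theta\int^t\big(\tfrac12B-F[v]\big)\,dt'\Big)
\]
is a supermartingale. Consequently, for stopping times $\mathsf t\leq\mathsf t'$,
\begin{equation}\label{e.path}
[v-u]_{\mathsf t}^{\mathsf t'}+c\int_{\mathsf t}^{\mathsf t'}|Dw|^2\,dt\leq\int_{\mathsf t}^{\mathsf t'}F[v]\,dt+\Ex.
\end{equation}
\end{lem}

\begin{proof}
Put $B:=H(Dv,x)-H(Du,x)-D_pH(Du,x)\cdot Dw$. Its bounds follow from~\eqref{e.convex}. Subtracting $F[u]=0$ from $F[v]$ gives $\partial_tw+\tr(AD^2w)+b\cdot Dw=B-F[v]$, and It\^o's formula gives~\eqref{e.ito}. The process in the statement is a constant multiple of $\exp(-\theta\mathcal N-\frac\theta2\int B)$, which is a supermartingale as soon as $\theta\,d\langle\mathcal N\rangle\leq B\,dt$. Optional stopping and Markov's inequality give~\eqref{e.path}.
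\end{proof}

\begin{lem}\label{l.local}
Suppose that the coefficients of $\omega$ and $\tilde\omega$ agree in an open set $U\subseteq\Rd$. Suppose also that $X$ stays in $U$ with probability at least $1-\delta\geq\frac12$ under both $P^\omega_z$ and $P^{\tilde\omega}_z$. Then
\[
|u(z,\omega)-u(z,\tilde\omega)|\leq C\delta\qquad\mbox{and}\qquad\|P^\omega_z-P^{\tilde\omega}_z\|\leq C\delta^{1/4}.
\]
\end{lem}

\begin{proof}
Take $v=u(\cdot,\tilde\omega)$ in Lemma~\ref{l.super} and stop at the exit from $U$. Let $\mathcal S$ be the event that $X$ stays in $U$. Since $F[v]=0$ in $U$ and $w(n,\cdot)=0$,
\[
E^\omega_z\Big[\one_{\mathcal S}\exp\Big(\frac\theta2\int B\Big)\Big]\leq\exp(-\theta w(z)).
\]
Thus $\exp(-\theta w(z))\geq1-\delta$, and by symmetry $\exp(\theta w(z))\geq1-\delta$. This is the first estimate. Inserting it in the display gives $E^\omega_z[\one_{\mathcal S}\int|Dw|^2]\leq C\delta$.

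Now stop $X$ when it leaves $U$ or when $\int|Dw|^2$ reaches $\delta^{1/2}$. Under $P^\omega_z$, this happens with probability at most $C\delta^{1/2}$. In $U$ the two drifts differ by at most $C|Dw|$, so by Girsanov's theorem the stopped laws have relative entropy at most $C\delta^{1/2}$. Pinsker's inequality completes the proof.
\end{proof}

\section{Ballisticity off the flat spot}\label{s.ball}

From here to the end of Section~\ref{s.main}, we fix $p$ and $q$ as in Theorem~\ref{t.main}. The set $\{\barH<\barH(p)\}$ is open and nonempty. Since $d\geq2$, we may choose $\nu\in\Z^d\setminus\R q$ and $t_0>0$ such that
\[
p_0:=p+t_0\nu\quad\mbox{satisfies}\quad\kappa:=\barH(p)-\barH(p_0)>0.
\]
We then choose $\sigma\in\Z^d$ with
\[
\sigma\cdot\nu=0\qquad\mbox{and}\qquad\sigma\cdot q<0.
\]
Constants may depend on these choices. We call $h(x):=\nu\cdot x$ the \emph{height} of $x$, and set $c_0:=\kappa/t_0$ and $N:=\lfloor c_0n/2\rfloor$. To avoid rounding, $n$ tends to infinity along the factorials.

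Let $\Q(d\omega,dX):=\P(d\omega)P^\omega_{(0,0)}(dX)$, and write $\E$ for its expectation. The symbol $\Av_i$ stands for $N^{-1}$ times the sum over the levels $i\in\{1,\dots,N\}$ under consideration. A family of random variables $Y_i$, depending on $n$, is called \emph{tame} if it is uniformly integrable on average:
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\Av_i\E\big[(|Y_i|-M)_+\big]=0.
\]
Sums and conditional expectations of tame families are tame.

For integers $0\leq k<n$ and levels $i,a$, define
\begin{gather*}
o_k:=\sup_{k\leq t\leq k+1}|h(X_t)-h(X_k)|,\qquad\Theta_i:=\sum_{k<n}\exp\big(o_k-|h(X_k)-i|\big),\\
k_a:=\min\{k\in\N:h(X_k)\geq a\}\wedge n.
\end{gather*}
The time spent within a fixed distance of $\{h=i\}$ is at most $C\Theta_i$. For $R\geq1$, let $\mathcal R_a$ be the event that
\[
h(X_{k_a})\geq a,\qquad h(X_t)<a+\frac R2\ \mbox{ for }t\leq k_a,\qquad h(X_t)>a-\frac R2\ \mbox{ for }t\geq k_a.
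\]

\begin{prop}\label{p.ball}
We have $\Q[h(X_n)\geq N]\to1$, the family $\Theta_i$ is tame, and
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\Av_a\Q[\mathcal R_a^c]=0.
\]
\end{prop}

\begin{proof}
Cut $[0,n]$ into intervals of length $s\in\N$, and put $x_k:=X_{ks}$ and $d_k:=x_{k+1}-x_k$. Let $r_k$ be the supremum of $|X_t-x_k|$ over the $k$th interval if this exceeds $2C_0s$, and $r_k:=0$ otherwise. By~\eqref{e.disp}, $\E[r_k]\leq C$. Set $y_k:=(c_0s-h(d_k))_++2|\nu|r_k$. The first two steps show that
\begin{equation}\label{e.deficit}
\lim_{s\to\infty}\limsup_{n\to\infty}\frac1n\E\Big[\sum_ky_k\Big]=0.
\end{equation}

\emph{Step 1.} Bad cells are rarely visited. Fix $\eta>0$ and tile $\Rd$ by the cells $s(z+[0,1)^d)$, $z\in\Z^d$. Let $p'\in\{p,p_0\}$. By Lemma~\ref{l.local} and~\eqref{e.disp}, for $x$ in a given cell, $u_{p',s}(0,x)$ differs by at most $C$ from its conditional expectation given the variables within distance $Cs$ of the cell. Call the cell \emph{good} if this conditional expectation is at least $p'\cdot x-s\barH(p')-\eta s$, for all $x$ in the cell and both values of $p'$.

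By Proposition~\ref{p.known}(i)--(ii) and stationarity, the probability that a cell is bad tends to zero as $s\to\infty$. The states of the cells have a range of dependence which, measured in cells, does not depend on $s$.

Let $N_b\leq n/s$ be the number of distinct bad cells containing some $x_k$ with $k<n/s$. With probability at least $1-C/s$ we have $\sum r_k\leq n$. In that case the points $x_k$ lie in a connected union of at most $Cn/s$ cells containing the origin. There are at most $C^{n/s}$ such unions. For large $s$, a union bound shows that the probability that one of them contains $\eta n/s$ bad cells tends to zero with $n$. Hence $\limsup_nn^{-1}\E[sN_b]\leq\eta+C/s$.

\smallskip
\emph{Step 2.} The proof of~\eqref{e.deficit}. Define
\[
\epsilon_k:=[u]_{ks}^{(k+1)s}+p\cdot d_k+s\barH(p).
\]
The sum of the $\epsilon_k$ is $u(0,0)+n\barH(p)$, which is $o(n)$ in $L^1$. We apply~\eqref{e.path} on the $k$th interval with $v=u_{p',s}(t-ks,x)$, for both values of $p'$. If $x_k$ lies in a good cell, this gives
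\begin{equation}\label{e.goodcell}
\epsilon_k\geq t_0(c_0s-h(d_k))_+-\eta s-\Ex_k.
\end{equation}
We also apply it with $v=\phi(x)+t\barH(p_0)$, where $\phi$ is given by Proposition~\ref{p.known}(iii) for the slope $p_0$. With $\tilde\phi:=\phi-p\cdot x$, we get for every $k$
\begin{equation}\label{e.anycell}
\epsilon_k\geq\kappa s+\tilde\phi(x_k)-\tilde\phi(x_{k+1})-\Ex_k.
\end{equation}

Now scan the indices in increasing order. If $x_k$ lies in a good cell, use~\eqref{e.goodcell} and pass to $k+1$. Otherwise, let $k'<n/s$ be the last index with $x_{k'}$ in the same cell, sum~\eqref{e.anycell} from $k$ to $k'$, and pass to $k'+1$. Since $\tilde\phi$ is Lipschitz, its terms in this sum add up to at least $-Cs-Cr_{k'}$. The second case occurs at most $N_b$ times. Since $y_k\leq Cs+Cr_k$ for every $k$, we obtain
\[
\sum_ky_k\leq C\Big(|u(0,0)+n\barH(p)|+\eta n+sN_b+\sum_k(\Ex_k+r_k)\Big).
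\]
Take expectations, and let $n\to\infty$, $s\to\infty$ and $\eta\to0$ in this order.

\smallskip
\emph{Step 3.} The conclusion. From~\eqref{e.deficit} we get $\E[(c_0n-h(X_n))_+]=o(n)$, which gives the first assertion. Call the $k$th interval \emph{regular} if
\[
\sum_{l=k}^{k'}y_l\leq\tfrac12c_0s(k'-k+1)\quad\mbox{for all }k'\geq k.
\]
By the Hardy-Littlewood maximal inequality, at most $Cs^{-1}\sum_ly_l$ intervals are irregular. If $t$ lies in a regular interval, then
\[
\Gamma_t:=\sup_{t\leq t'\leq n}\big(\tfrac12c_0(t'-t)-h(X_{t'})+h(X_t)\big)\leq Cs.
\]
Therefore
\begin{equation}\label{e.tight}
\lim_{M\to\infty}\limsup_{n\to\infty}\frac1n\sum_{k\leq n}\Q[\Gamma_k>M]=0.
\end{equation}

Consider the integers $k$ with $\Gamma_k\leq M$ and $o_k\leq M$. At most $C(M+1)$ of them have $h(X_k)$ in a given unit interval, so their contribution to $\Theta_i$ is bounded by a constant depending on $M$. The other $k$ contribute at most $C\exp(o_k)$ each to $\sum_i\Theta_i$. As $o_k$ has Gaussian tails, \eqref{e.tight} and the Cauchy-Schwarz inequality show that $\Theta_i$ is tame.

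Finally, suppose that $h(X_n)\geq N$ and $\mathcal R_a$ fails. Then there is $k<n$ such that $a\in(h(X_k),h(X_k)+o_k]$ and $\max\{o_k,\Gamma_{k+1}\}\geq R/2$. Each $k$ accounts for at most $1+o_k$ levels, so the last assertion also follows from~\eqref{e.tight}.
\end{proof}

\section{Sliding the medium}\label{s.slide}

\subsection{A heuristic proof of Theorem~\ref{t.main}}
This subsection is not used in the proofs. Slide the part of the medium above a level $i$ by $\sigma$. The law of the medium does not change, so neither does the mean optimal cost. Suppose that the optimal path can follow the slide by an adjustment confined to $L$ levels, with a small mean cost. Then we can slide at one level in every $L$, and move the endpoint of the path by $\pm\sigma N/L$ at a cost $o(N/L)$. For the slopes $p\pm q$ this displacement is worth $|q\cdot\sigma|N/L$, which is the strict inequality we want.

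The trouble is that the mean cost of a slide might vanish by cancellation. The original path could lose on average, with the loss made up by an occasional switch to a distant competitor. Such switches cannot be added up over many slides. We must therefore show that a slab of the medium, seen from the points at which the path enters and leaves it, has nearly the same law before and after a slide.

These points have only polynomially many plausible positions. For a slab of thickness about $R^2$, the law in question thus has entropy $O(\log R)$ relative to the product measure. We weight the slide at distance $j\in[R,R^2)$ from the entry level by $1/j$, for a total weight of about $\log R$. Slides below the slab are invisible, so we may include them with the opposite sign. The resulting kernel is that of a truncated Hilbert transform, and it is small in $L^2$ on most ranges of scales. This gives exactly the gain we need over $\log R$.

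\subsection{The effect of one slide}
Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. For $1\leq i\leq N$, define
\[
\Psi_i(x):=x+\chi(h(x)-i)\sigma.
\]
These diffeomorphisms commute, fix the origin and preserve heights. Each restricts to a bijection of $\Z^d$. We define $T_i\omega$ by $(T_i\omega)_{\Psi_i(z)}=\omega_z$. As a permutation of the coordinates, $T_i$ preserves $\P$. Replacing $\sigma$ by $-\sigma$ replaces $T_i$ by $T_i^{-1}$, and everything in this section holds for both signs.

Let $r_0:=\Lambda|\nu|+1$, and call $\{|h-i|\leq r_0\}$ the $i$th \emph{gap}. By~\eqref{e.local} and~\eqref{e.stat}, if $x$ is outside this gap, the coefficients of $T_i\omega$ at $\Psi_i(x)$ equal those of $\omega$ at $x$. Set
\begin{equation}\label{e.vi}
v_i(t,x):=u(t,\Psi_i(x),T_i\omega)-p\cdot(\Psi_i(x)-x),\qquad w_i:=v_i-u.
\end{equation}
Then $w_i(n,\cdot)=0$. Moreover $F[v_i]=0$ outside the gap, and $|F[v_i]|\leq C$ by Proposition~\ref{p.known}(i).

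We let $T_i$ act on $\mathbf x:=(\omega,X_0,X_1,\dots,X_n)$ by applying $\Psi_i$ to each $X_k$. It leaves every $k_a$ unchanged.

\begin{lem}\label{l.slide}
There are positive functions $\rho_i(\mathbf x)$ such that
\begin{equation}\label{e.rho}
\E[G]=\E[\rho_i\,G\circ T_i]\quad\mbox{for all bounded measurable }G(\mathbf x).
\end{equation}
The families $\sup_t|w_i(t,X_t)|$ and $(\log\rho_i)_-$ are tame.
\end{lem}

\begin{proof}
\emph{Step 1.} The estimate of $w_i$. By~\eqref{e.path} on $[0,n]$,
\begin{equation}\label{e.wi}
w_i(0,0)+c\int_0^n|Dw_i|^2\,dt\leq C\Theta_i+\Ex.
\end{equation}
In particular, $w_i(0,0)\leq CE^\omega_{(0,0)}[\Theta_i]+C$. Since $w_i(0,0)=u(0,0,T_i\omega)-u(0,0,\omega)$, the same argument for the inverse slide gives $-w_i(0,0)\leq CE^{T_i\omega}_{(0,0)}[\Theta_i]+C$. Hence $w_i(0,0)$ is tame. By~\eqref{e.wi}, so is $\int|Dw_i|^2$, and by~\eqref{e.ito}, so is $\sup_t|w_i(t,X_t)|$.

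\smallskip
\emph{Step 2.} The change of drift. Let $P:=P^\omega_{(0,0)}$, and let $\tilde P$ be the law of $\Psi_i^{-1}(X)$ under $P^{T_i\omega}_{(0,0)}$. This is a diffusion with a uniformly elliptic Lipschitz matrix $\tilde A$ and a bounded drift $\tilde b$. Outside the gap, $\tilde A=A$ and $\tilde b=-D_pH(Dv_i,x)$. Let $P'$ be the diffusion with matrix $A$ and drift $\tilde b$.

Denote the transition densities of these three laws from time $k$ to $k+1$ by $\mathsf p_k$, $\tilde{\mathsf p}_k$ and $\mathsf p_k'$. Since $T_i$ preserves $\P$, \eqref{e.rho} holds with $\rho_i=\prod_k(\tilde{\mathsf p}_k/\mathsf p_k)(X_k,X_{k+1})$. Thus
\[
-\log\rho_i=\log Y+\sum_k\ell_k,\qquad Y:=\prod_k\frac{\mathsf p_k}{\mathsf p'_k},\quad\ell_k:=\log\frac{\mathsf p'_k}{\tilde{\mathsf p}_k}.
\]
If $Y':=dP/dP'$ is the density on continuous paths, then $Y/Y'$ has mean one under $P$. By Markov's inequality and Girsanov's formula,
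\[
\log Y\leq\log Y'+\Ex\leq C\int_0^n|b-\tilde b|^2\,dt+\Ex\leq C\int_0^n|Dw_i|^2\,dt+C\Theta_i+\Ex.
\]
Hence $(\log Y)_+$ is tame.

\smallskip
\emph{Step 3.} The change of diffusion matrix. Condition on $\omega$ and $X_k=x$, and put $r:=|h(x)-i|$. The diffusions $P'$ and $\tilde P$ agree until they enter the gap. Since $|\ell_k|\wedge1\leq C|1-\exp(-\ell_k)|$, \eqref{e.disp} gives
\[
\int(|\ell_k|\wedge1)\,\mathsf p'_k\,dy\leq C\int|\mathsf p'_k-\tilde{\mathsf p}_k|\,dy\leq C\exp(-cr^2).
\]
By~\eqref{e.heat}, $\ell_k^2\leq C(|\ell_k|\wedge1)^{1/2}(1+|y-x|^4)$. As the drifts are bounded, each moment of $\mathsf p_k/\mathsf p'_k$ under $\mathsf p'_k$ is bounded. H\"older's inequality therefore yields $\int\ell_k^2\,\mathsf p_k\,dy\leq C\exp(-2r)$.

For any $M\geq1$, the terms with $|\ell_k|\leq M\exp(-|h(X_k)-i|)$ contribute at most $M\Theta_i$ to $\sum_k|\ell_k|$. By the last estimate, the others contribute at most $CM^{-1}\E[\Theta_i]$ to its mean. Hence $\sum_k|\ell_k|$ is tame.
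\end{proof}

It follows from~\eqref{e.rho} that, for every event $\mathcal S$ and every $M$,
\begin{equation}\label{e.contig}
\Q[T_i\mathbf x\in\mathcal S]\leq\exp(M)\,\Q[\mathcal S]+\Q[\rho_i<\exp(-M)].
\end{equation}

\section{The medium seen from the optimal path}\label{s.inv}

Let $R\geq2r_0+2$ be an integer and put $L:=2R^2$. We consider levels $L\leq a\leq N-L$ and write $a':=a+L$. For $z=(k,x)$, let $\hat z$ be obtained by rounding each coordinate of $x$ down to $R^{-1}\Z$, and write $z+\sigma:=(k,x+\sigma)$. Set
\[
z_a:=(k_a,X_{k_a}),\qquad\mathcal D_a:=\big\{a\leq h(X_{k_a})<a+R/2,\ h(X_{k_{a'}})\geq a'\big\}.
\]
Let $\omega_{\geq a}$ be the restriction of $\omega$ to $\{h\geq a\}$.

On $\mathcal D_a$, we define $\pi_a(\mathbf x)$ to be the triple
\[
(\omega_{\geq a-R},\hat z_a,\hat z_{a'})
\]
modulo simultaneous translations of its three entries by multiples of $\sigma$. Off $\mathcal D_a$, we give $\pi_a$ an extra value $\dagger$. Let $Q_a$ be the law of $\pi_a$.

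Slides preserve $\mathcal D_a$. A slide at a level $i\leq a-R$ translates the whole triple, so
\begin{equation}\label{e.below}
\pi_a\circ T_i=\pi_a\quad\mbox{for }i\leq a-R.
\end{equation}
If $a+R\leq i\leq a'$, then $\pi_a\circ T_i=\overline T_i\circ\pi_a$. Here $\overline T_i$ is the bijection which fixes $\dagger$ and sends $(\omega,\hat z,\hat z')$ to $(T_i\omega,\hat z,\hat z'+\sigma)$.

\begin{prop}\label{p.inv}
For every $\ep>0$ and integer $R_0\geq2r_0+2$, there is $R_*$ with the following property. For all large $n$, there are integers $R\in[R_0,R_*]$ and $j\in[R,R^2)$ such that
\[
\Av_a\big\|Q_a-(\overline T_{a+j})_*Q_a\big\|\leq\ep.
\]
\end{prop}

\subsection{The entropy bound}

\begin{lem}\label{l.ent}
There is a $\sigma$-finite measure $\Pi_a$, invariant under $\overline T_i$ for $a+R\leq i\leq a'$, such that $Q_a\ll\Pi_a$ and $\Phi_a:=\log\frac{dQ_a}{d\Pi_a}(\pi_a)$ satisfies
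\[
\limsup_{n\to\infty}\Av_a\E|\Phi_a|\leq C\log R.
\]
\end{lem}

\begin{proof}
\emph{Step 1.} The reference measure. Translate $(\omega_{\geq a-R},\hat z_a,\hat z_{a'})$ by the multiple of $\sigma$ for which the spatial component $y$ of $\hat z_{a'}$ satisfies $0\leq\sigma\cdot y<|\sigma|^2$. For the translated triple, put
\[
\zeta_1:=(\omega_{\geq a'},\hat z_{a'}),\qquad\zeta_2:=\omega|_{\{a-R\leq h<a'\}},\qquad\zeta_3:=\hat z_{a'}-\hat z_a.
\]
These variables are defined for all $\mathbf x$, and on $\mathcal D_a$ they are coordinates for $\pi_a$. The map $\overline T_i$ fixes $\zeta_1$, permutes the entries of $\zeta_2$ and adds $\sigma$ to $\zeta_3$.

Let $\Pi_a$ be the product of the law of $\zeta_1$, the i.i.d.\ law for $\zeta_2$ and the counting measure for $\zeta_3$, together with a mass $Q_a(\dagger)$ at $\dagger$. It is invariant under $\overline T_i$, and $\Phi_a=0$ off $\mathcal D_a$.

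\smallskip
\emph{Step 2.} A telescoping bound. We write $\Ent$ for Shannon entropy and $I$ for mutual information, and set $J_a:=I(\omega_{\geq a};\hat z_a)$. A random element $Y$ of $\Z\times R^{-1}\Z^d$ satisfies $\Ent(Y)\leq C\log(2+R\,\E|Y|)$. In particular, $0\leq J_a\leq C\log(nR)$.

Before the translation, the variables in the slab $\{a-R\leq h<a'\}$ are independent of $\omega_{\geq a'}$. By the chain rule, their mutual information with $(\omega_{\geq a'},\hat z_{a'})$ is
\begin{equation}\label{e.mutual}
I(\omega_{\geq a-R};\hat z_{a'})-J_{a'}\leq J_{a-R}-J_{a'}+\Ent(\hat z_{a'}-\hat z_{a-R}).
\end{equation}
This is the relative entropy of a joint law with respect to the product of its marginals. Apply the translation of Step~1 to both laws. The first becomes the law of $(\zeta_1,\zeta_2)$. The second becomes the product of the law of $\zeta_1$ and the i.i.d.\ law, because the translation is determined by $\hat z_{a'}$ and preserves the slab. Relative entropy does not increase under a map. Hence the corresponding density $f(\zeta_1,\zeta_2)$ exists, and $\E[\log f]$ is at most the right side of~\eqref{e.mutual}.

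On $\mathcal D_a$, $\exp(\Phi_a)$ is $f$ times the conditional probability, given $(\zeta_1,\zeta_2)$, of the observed value of $(\one_{\mathcal D_a},\zeta_3)$. Since $\E|\log f|\leq\E[\log f]+2$, we obtain
\[
\E|\Phi_a|\leq J_{a-R}-J_{a'}+\Ent(\hat z_{a'}-\hat z_{a-R})+\Ent(\hat z_{a'}-\hat z_a)+C.
\]
The average of $J_{a-R}-J_{a'}$ is at most $CLN^{-1}\log(nR)$, which tends to zero with $n$. Each unit time step belongs to $[k_{a-R},k_{a'}]$ for at most $L+R$ values of $a$. The two increments therefore have mean length at most $CL$ on average over $a$. By Jensen's inequality, their entropies average to at most $C\log R$.
\end{proof}

\subsection{The Hilbert transform argument}

\begin{proof}[Proof of Proposition~\ref{p.inv}]
We use three parameters $M$, $K$ and $l_*$, to be chosen in this order.

\smallskip
\emph{Step 1.} The choice of scale. Let $\mathcal B_i:=\{\rho_i\geq\exp(-M)\}$ and
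\[
\xi_i:=\one_{\mathcal B_i}-(\one_{\mathcal B_i}/\rho_i)\circ T_i^{-1},
\]
with $\xi_i:=0$ for $i\notin[1,N]$. Then $|\xi_i|\leq\exp(M)$, and by~\eqref{e.rho},
\begin{equation}\label{e.xi}
\E[\xi_iG]=\E[\one_{\mathcal B_i}(G-G\circ T_i)].
\end{equation}
Note that $\xi_i$ does not depend on $R$ or $a$. Put $R_l:=R_0^{2^l}$ and
\[
\mathcal H_l\xi(a):=\sum_{R_l\leq|j|<R_{l+1}}\frac{\xi_{a+j}}j.
\]
The Fourier multiplier of $\mathcal H_l$ at $\vartheta\in[-\pi,\pi]$ has modulus
\[
2\Big|\sum_{R_l\leq j<R_{l+1}}\frac{\sin j\vartheta}j\Big|\leq C\min\Big\{1,\ R_{l+1}|\vartheta|,\ \frac1{R_l|\vartheta|}\Big\}.
\]
These bounds follow from $|\sin t|\leq|t|$ and summation by parts. The sum of their squares over $l$ is bounded uniformly in $\vartheta$. By Plancherel's identity,
\[
\sum_{l\geq0}\sum_{a\in\Z}|\mathcal H_l\xi(a)|^2\leq C\exp(2M)N.
\]
Hence, for each $n$, there is $l<l_*$ with
\begin{equation}\label{e.hilbert}
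\Av_a\E|\mathcal H_l\xi(a)|\leq C\exp(M)\,l_*^{-1/2}.
\end{equation}
We take $R:=R_l$ and $R_*:=R_{l_*}$.

\smallskip
\emph{Step 2.} The choice of $j$. Let $G_a$ be $\Phi_a$ truncated to $[-K\log R,K\log R]$. By~\eqref{e.below} and~\eqref{e.xi}, $\E[\xi_{a+j}G_a]=0$ for $j\leq-R$. Therefore
\begin{multline*}
\sum_{R\leq j<R^2}\frac1j\Av_a\E\big[\one_{\mathcal B_{a+j}}(G_a-G_a\circ T_{a+j})\big]\\
=\Av_a\E[G_a\,\mathcal H_l\xi(a)]\leq CK\exp(M)\,l_*^{-1/2}\log R.
\end{multline*}
The weights $1/j$ add up to at least $\log R$. So there is $j\in[R,R^2)$ such that, with $i:=a+j$,
\begin{equation}\label{e.onej}
\Av_a\E\big[\one_{\mathcal B_i}(G_a-G_a\circ T_i)\big]\leq CK\exp(M)\,l_*^{-1/2}.
\end{equation}

\smallskip
\emph{Step 3.} Removing the truncations. Let $\Delta_a:=\Phi_a-\Phi_a\circ T_i$. Since $\overline T_i$ preserves $\Pi_a$, the density of $(\overline T_i^{-1})_*Q_a$ with respect to $Q_a$ is $\exp(-\Delta_a)$. By~\eqref{e.rho}, this density is also $\E[\rho_i\,|\,\pi_a]$.

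It follows that $\E[\Delta_a]$ is the relative entropy of $Q_a$ with respect to $(\overline T_i^{-1})_*Q_a$. It also follows that
\[
(\Delta_a)_+\leq\E[(\log\rho_i)_-\,|\,\pi_a]\qquad\mbox{and}\qquad\Q[\Delta_a<-r]\leq\exp(-r).
\]
By Lemma~\ref{l.slide}, $\Delta_a$ is thus tame, uniformly in $R$ and $j$.

We have $|G_a-G_a\circ T_i|\leq|\Delta_a|$, and $\one_{\mathcal B_i}(G_a-G_a\circ T_i)=\Delta_a$ outside
\[
\mathcal S_a:=\mathcal B_i^c\cup\{|\Phi_a|>K\log R\}\cup\{|\Phi_a\circ T_i|>K\log R\}.
\]
By Lemma~\ref{l.ent} and~\eqref{e.contig}, for large $n$,
\[
\Av_a\Q[\mathcal S_a]\leq2\Av_i\Q[\mathcal B_i^c]+C\exp(M)/K.
\]
By tameness, we can choose $M$ and then $K$ so that $2\Av_a\E[|\Delta_a|\one_{\mathcal S_a}]\leq\ep^2$ for large $n$. We then choose $l_*$ so that the right side of~\eqref{e.onej} is at most $\ep^2$. This gives $\Av_a\E[\Delta_a]\leq2\ep^2$, and Pinsker's inequality completes the proof.
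\end{proof}

\section{Strict convexity of the effective Hamiltonian}\label{s.main}

By Propositions~\ref{p.known} and~\ref{p.inv}, there is a sequence of triples $(n,R,j)$, with $R\leq j<R^2$ and $R\to\infty$, along which
\begin{equation}\label{e.seq}
\Av_a\|Q_a-(\overline T_{a+j})_*Q_a\|\to0,
\end{equation}
and along which $n$ grows so fast that $L/n\to0$ and
\begin{equation}\label{e.fast}
\E[u_{p',n}(0,0)]=-n\barH(p')+o(n/L)\quad\mbox{for }p'\in\{p,p+q,p-q\}.
\end{equation}
All limits in this section are taken along this sequence. We write $T:=T_{a+j}$ and $[f]_a:=[f]_{k_a}^{k_{a'}}$. We let $v^\pm$ and $w^\pm$ be the functions in~\eqref{e.vi} for the slides $T^{\pm1}$. Note that~\eqref{e.seq} holds for $\overline T_{a+j}^{-1}$ as well.

A family $Y_a$ is called \emph{negligible} if $\Av_a\E[|Y_a|\wedge1]\to0$. By~\eqref{e.contig} and Lemma~\ref{l.slide}, if $Y_a(\mathbf x)$ is negligible, then so is $Y_a\circ T^{\pm1}$. We say that the block $[a,a']$ is \emph{clean} on the event $\mathcal C_a:=\mathcal R_a\cap\mathcal R_{a'}\subseteq\mathcal D_a$. By Proposition~\ref{p.ball}, $\one_{\mathcal C_a^c}$ is negligible.

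\subsection{Quenched consequences of the invariance}
For $z=(k,x)$ with $k$ an integer, let $\K(\omega,z)$ be the law under $P^\omega_z$ of $\hat z'-\hat z$. Here $z'=(k',X_{k'})$, and $k'$ is the first integer time from $k$ on at which $h(X)\geq a'$, or $n$ if there is none. By the Markov property, $\K(\omega,z_a)$ is the conditional law of $\hat z_{a'}-\hat z_a$ given $\omega$ and the path up to time $k_a$. We write $\K+\sigma$ for its translate by $\sigma$.

\begin{lem}\label{l.quenched}
The families $\|\K(T^{\pm1}\omega,z_a)-(\K(\omega,z_a)\pm\sigma)\|$ are negligible, and
\begin{equation}\label{e.ward}
\Av_a\E\big[[w^+]_a+[w^-]_a\big]\to0.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.} We remove the dependence on the medium below the level $a-R$. The coefficients in $U:=\{h>a-R/2\}$ depend only on $\omega_{\geq a-R}$. Let $\beta(\omega,z)$ be the probability under $P^\omega_z$ that $X$ does not stay in $U$. Both $\beta(\omega,z_a)$ and $\beta(\omega,z_{a'})$ have mean at most $\Q[\mathcal R_a^c]$.

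On $\mathcal D_a$, \eqref{e.disp} and~\eqref{e.heat} show that rounding $z_a$ and $z_{a'}$ changes these two numbers, and also $\K(\omega,z_a)$, by at most $CR^{-\alpha}$. Hence there is a sequence $\delta\to0$ such that
\[
\Av_a\Q\big[\max\{\beta(\omega,\hat z_a),\beta(\omega,\hat z_{a'})\}>\delta\big]\to0.
\]

Put $u^\circ:=u-p\cdot x$. For a grid point $\hat z$, consider those $\tilde\omega$ with $\tilde\omega_{\geq a-R}=\omega_{\geq a-R}$ and $\beta(\tilde\omega,\hat z)\leq\delta$. Let $\overline u(\omega,\hat z)$ and $\overline\K(\omega,\hat z)$ be the averages of $u^\circ(\hat z,\tilde\omega)$ and $\K(\tilde\omega,\hat z)$ over this set, with respect to the i.i.d.\ law of the remaining coordinates. If the set is null, take them to be zero and the Dirac mass at zero. By Fubini's theorem, almost surely the set is not null when it contains $\omega$.

The functions $\overline u$ and $\overline\K$ depend only on $(\omega_{\geq a-R},\hat z)$ modulo translations by $\sigma$. Set $g_a:=[u^\circ]_a$ and $\overline g_a:=(\overline u(\omega,\hat z_a)-\overline u(\omega,\hat z_{a'}))\one_{\mathcal D_a}$. By Lemma~\ref{l.local} and the Lipschitz bound on $u$,
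\begin{equation}\label{e.negl}
g_a-\overline g_a\quad\mbox{and}\quad\|\K(\omega,z_a)-\overline\K(\omega,\hat z_a)\|\quad\mbox{are negligible.}
\end{equation}

\smallskip
\emph{Step 2.} The kernels. We treat the sign $+$, the other being identical. Let $\zeta$ be the class of $(\omega_{\geq a-R},\hat z_a)$ modulo translations by $\sigma$, and let $\lambda$ be its law. Let $\mathsf S$ be the bijection of such classes induced by $(\omega,\hat z)\mapsto(T\omega,\hat z)$. In this step, ``close'' refers to a total variation distance whose average over $a$ tends to zero.

By~\eqref{e.negl}, the law of $(\zeta,\hat z_{a'}-\hat z_a)$ is close to $\lambda(d\zeta)\overline\K(\zeta,dy)$. On $\mathcal D_a$ this pair is a function of $\pi_a$, and $T$ acts on it by $(\zeta,y)\mapsto(\mathsf S\zeta,y+\sigma)$. By~\eqref{e.seq}, $\lambda(d\zeta)\overline\K(\zeta,dy)$ is therefore close to its image under this map. Taking first marginals, we see that $\lambda$ is close to $\mathsf S_*\lambda$. The last two statements together give
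\[
\Av_a\int\big\|\overline\K(\mathsf S\zeta)-(\overline\K(\zeta)+\sigma)\big\|\,d\lambda(\zeta)\to0.
\]
Since $T$ fixes $z_a$ on $\mathcal D_a$, the first assertion follows from~\eqref{e.negl} and its composition with $T$.

\smallskip
\emph{Step 3.} The proof of~\eqref{e.ward}. By~\eqref{e.vi}, $[w^\pm]_a=g_a\circ T^{\pm1}-g_a$. The variable $Y_a:=\overline g_a\circ T-\overline g_a$ is a function of $\pi_a$. By~\eqref{e.negl}, both $[w^+]_a-Y_a$ and $[w^-]_a+Y_a\circ T^{-1}$ are negligible.

Let $\varphi$ be the truncation to $[-M,M]$. By~\eqref{e.seq}, $\Av_a\E[\varphi(Y_a)-\varphi(Y_a\circ T^{-1})]\to0$. As $\varphi$ is odd, bounded and Lipschitz, we get
\[
\Av_a\E\big[\varphi([w^+]_a)+\varphi([w^-]_a)\big]\to0.
\]
The families $[w^\pm]_a$ are tame by Lemma~\ref{l.slide}, so we may let $M\to\infty$.
\end{proof}

\subsection{Adding up the slides}

\begin{proof}[Proof of Theorem~\ref{t.main}]
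Split the levels $L\leq a\leq N-L$ into their $L$ residue classes modulo $L$. For a class $\mathcal I$ and a sign, let $\Psi^*$ be the composition of the maps $\Psi_{a+j}^{\pm1}$ over $a\in\mathcal I$. Let $\omega^*$ be the image of $\omega$ under the corresponding slides. It has law $\P$. Define
\begin{gather*}
u^*:=u_{p\pm q,n}(\cdot,\omega^*),\qquad V^\pm(t,x):=u^*(t,\Psi^*(x))-p\cdot(\Psi^*(x)-x),\\
W^\pm:=V^\pm-u.
\end{gather*}
In an expression indexed by $a$, these functions are those of the class of $a$. We have $|F[V^\pm]|\leq C$, and $F[V^\pm]=0$ outside the gaps at the levels $a+j$, $a\in\mathcal I$. Moreover,
\begin{equation}\label{e.ends}
\begin{aligned}
\E[W^\pm(0,0)]&=\E[u_{p\pm q,n}(0,0)]-\E[u_{p,n}(0,0)],\\
W^\pm(n,x)&=q\cdot(\pm\Psi^*(x))\leq\pm q\cdot x-|q\cdot\sigma|\,|\mathcal I|\,\one_{\{h(x)\geq N\}}.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 1.} Reduction to clean blocks. If the block $[a,a']$ is clean, the path visits the gap at the level $a+j$ only during $[k_a,k_{a'}]$. During that interval it stays in the strip
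\[
\Sigma_a:=\{a-R/2<h<a'+R/2\},
\]
which meets no other gap of the class. Hence, by~\eqref{e.path},
\begin{equation}\label{e.cleanbd}
[W^\pm]_a\leq C\Theta_{a+j}+\Ex_a\quad\mbox{on }\mathcal C_a.
\end{equation}
We also apply~\eqref{e.path} to the blocks which are not clean, and to the time intervals before the first block and after the last. The only gaps visited during these intervals are those of blocks which are not clean. Thus
\[
[W^\pm]_0^n\leq\sum_{a\in\mathcal I}\Big([W^\pm]_a\one_{\mathcal C_a}+(C\Theta_{a+j}+\Ex_a)\one_{\mathcal C_a^c}\Big)+\Ex.
\]
We take expectations and average over the classes. Since $\Theta_{a+j}$ is tame and $\one_{\mathcal C_a^c}$ is negligible,
\begin{equation}\label{e.sum}
\frac1L\sum_{\mathcal I}\E\big[[W^\pm]_0^n\big]\leq\frac NL\Big(\Av_a\E\big[[W^\pm]_a\one_{\mathcal C_a}\big]+o(1)\Big).
\end{equation}

\smallskip
\emph{Step 2.} Put $Z_a^\pm:=[V^\pm-v^\pm]_a$, so that $[W^\pm]_a=Z_a^\pm+[w^\pm]_a$. We claim that
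\begin{equation}\label{e.Z}
\limsup\Av_a\E[Z_a^\pm\one_{\mathcal C_a}]\leq0.
\end{equation}
We treat the sign $+$ and drop it from the notation. Let $m$ be the number of elements of $\mathcal I$ below $a$. In $\Sigma_a$ we have $\Psi^*=\Psi_{a+j}+m\sigma$, and the function $u^*(t,x+m\sigma)$ solves the equation with the coefficients of $T\omega$. Set
\[
f(t,x):=u^*(t,x+m\sigma)-u(t,x,T\omega).
\]
This function is Lipschitz, and on $\mathcal C_a$ we have $Z_a=f(z_a)-f(z_{a'}+\sigma)$.

Condition on $\omega$ and the path up to time $k_a$, and suppose that $a\leq h(X_{k_a})<a+R/2$. Fix $M\geq1$ and define, for increments $y$ on the grid,
\[
\psi(y):=\exp\Big(\theta\min\{f(z_a)-f(\hat z_a+y),M\}\Big).
\]
Let $\beta'(\omega,z_a)$ be the probability under $P^\omega_{z_a}$ of leaving $\Sigma_a$ by the time $k'$ in the definition of $\K$. Its mean is at most $\Q[\mathcal C_a^c]$. It is therefore negligible, and so is its composition with $T$.

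We apply Lemma~\ref{l.super} in the medium $T\omega$, with $w=f$, stopping at $k'$ or at the exit from $\Sigma_a$. Allowing for the rounding, we obtain
\[
\int\psi\,d\K(T\omega,z_a)\leq\exp(C/R)+\exp(\theta M)\,\beta'(T\omega,z_a).
\]
On $\mathcal C_a$, we have $\exp(\theta(Z_a\wedge M))\leq\exp(C/R)\,\psi(\hat z_{a'}-\hat z_a+\sigma)$, and the conditional law of the argument of $\psi$ is $\K(\omega,z_a)+\sigma$. Since $\psi\leq\exp(\theta M)$, Lemma~\ref{l.quenched} gives
\[
\limsup\Av_a\E\big[\exp(\theta(Z_a\wedge M))\one_{\mathcal C_a}\big]\leq1.
\]
Now use the inequality
\[
Z_a\leq\theta^{-1}\big(\exp(\theta(Z_a\wedge M))-1\big)+(Z_a-M)_+
\]
and the fact that $\Av_a\Q[\mathcal C_a]\to1$. The left side of~\eqref{e.Z} is then at most $\limsup\Av_a\E[(Z_a-M)_+\one_{\mathcal C_a}]$. By~\eqref{e.cleanbd} and Lemma~\ref{l.slide}, $(Z_a)_+\one_{\mathcal C_a}$ is tame. Letting $M\to\infty$ proves~\eqref{e.Z}.

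\smallskip
\emph{Step 3.} The conclusion. As $[w^\pm]_a$ is tame, \eqref{e.ward} remains true with a factor $\one_{\mathcal C_a}$ inserted. Add~\eqref{e.sum} for the two signs and use~\eqref{e.Z} to get
\[
\frac1L\sum_{\mathcal I}\E\big[[W^+]_0^n+[W^-]_0^n\big]\leq o(N/L).
\]
We bound the left side from below using~\eqref{e.ends}, \eqref{e.fast} and $\Q[h(X_n)\geq N]\to1$. The terms $\pm q\cdot X_n$ cancel, and the average size of a class is $(1-o(1))N/L$. The result is
\[
n\big(\barH(p+q)+\barH(p-q)-2\barH(p)\big)\geq\big(2|q\cdot\sigma|-o(1)\big)\frac NL.
\]
The right side is positive far enough along the sequence, which proves the inequality in the theorem. If a segment contains a point outside the flat spot, then so does its relative interior, and the last assertion follows.
\end{proof}

\section{Correctors and the limit shape}\label{s.cons}

\begin{proof}[Proof of Theorem~\ref{t.corr}]
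By Theorem~\ref{t.main}, $p$ is an extreme point of $\{\barH\leq\barH(p)\}$. The rest is the argument of Cardaliaguet and Souganidis~\cite{CS}, which we recall.

By Proposition~\ref{p.known}, the laws of $(A,H,v^\delta-v^\delta(0))$ are tight for locally uniform convergence. Let $(A,H,v)$ be a limit. The function $v$ is Lipschitz and, by stability, solves the equation in~\eqref{e.cell}. Its increments are stationary under $\Z^d$, and $\E[v(z)]=0$ for $z\in\Z^d$. The ergodic theorem gives a bounded random vector $r$ with $\E[r]=0$ such that $v(x)=r\cdot x+o(|x|)$ almost surely.

The difference of two Lipschitz solutions of $F=0$ solves a linear parabolic equation with a bounded drift. By~\eqref{e.disp}, it follows that $|u_{p',n}(0,0)-u_{p'',n}(0,0)|\leq Cn|p'-p''|$ for bounded slopes. The first limit in Proposition~\ref{p.known}(ii) therefore holds almost surely for all slopes at once.

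Apply the same observation to $u_{p+r,n}$ and $p\cdot x+v(x)+(t-n)\barH(p)$. Their terminal data differ by $o(|x|)$, so their values at $(0,0)$ differ by $o(n)$. Hence $\barH(p+r)=\barH(p)$ almost surely. The extreme point $p$ is thus the barycenter of a probability measure on $\{\barH\leq\barH(p)\}$, which forces $r=0$. Conditioning on $(A,H)$ gives a solution of~\eqref{e.cell} for almost every medium.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.diff}]
A convex function is differentiable where its subdifferential is a single point, and it is $C^1$ on any open set where it is differentiable. For $y\neq0$, the subdifferential $\partial\overline m_\mu(y)$ is a convex subset of $\{\barH=\mu\}$. By Theorem~\ref{t.main}, it is a point.

The function $\barH$ is affine on $\partial\overline L(y)$. If this set is not a point, then by Theorem~\ref{t.main} it lies in the flat spot, which is $\partial\overline L(0)$. In that case $\overline L$ has a common subgradient at $0$ and $y$, so it is affine on $[0,y]$. If the flat spot is a single point, then $\barH$ is affine on no segment, and the last assertion follows.
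\end{proof}

\end{document}
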